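\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\pmod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\avg}{\operatorname*{\mathbb{E}}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title[Gauss's sign and class numbers modulo 8]
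{Equidistribution of Gauss's sign and of class numbers modulo 8 via quartic Gauss sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write a prime $p\equiv1\pmod 4$ as $a^2+b^2$, with $a\equiv 1\pmod 4$ and $b\equiv a\cdot(\frac{p-1}{2})!\pmod p$. Gauss asked what governs the sign of $b$. We prove that this sign is equidistributed, with a power saving. It follows that the class number of $\Q(\sqrt{-p})$ is $2\pmod 8$ for half of the primes $p\equiv5\pmod 8$, and $6\pmod 8$ for the other half.

By a formula of Matthews, the sign is essentially a quartic Gauss sum times a Jacobi symbol. We show that these two factors do not correlate. The proof uses the circle method over $\Z[i]$, the functional equation of Kubota's Dirichlet series, and a summation formula for the Jacobi symbol in two variables.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

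Let $p$ be an odd prime and $w_p:=(\frac{p-1}{2})!$. Wilson's theorem gives $w_p^2\equiv(-1)^{(p+1)/2}\pmod p$, which determines $w_p$ modulo $p$ up to sign. The remaining sign is tied to class numbers. Let $h(D)$ denote the class number of the quadratic field of discriminant $D$. If $3<p\equiv3\pmod 4$, then $w_p\equiv(-1)^{(h(-p)+1)/2}\pmod p$; see Mordell \cite{Mor}. If $p\equiv1\pmod 4$, there are unique integers $a,b$ with
\begin{equation}\label{eq:ab}
p=a^2+b^2,\qquad a\equiv1\pmod 4,\qquad b\equiv aw_p\pmod p.
\end{equation}
Gauss \cite{Gau} raised the question of the sign of $b$ in his work on biquadratic residues. The congruence
\begin{equation}\label{eq:class}
h(-4p)\equiv 1-a+b\pmod 8
\end{equation}
also goes back to him. For $p\equiv5\pmod 8$ we have $b\equiv 2\pmod 4$, so knowing the sign of $b$ amounts to knowing the odd number $h(-4p)/2$ modulo $4$.

Much is known about the power of $2$ that divides the class number in such families. Divisibility by $4$ and $8$ is decided by Frobenius elements in a fixed number field; see Stevenhagen \cite{Ste}. Divisibility by $16$ was treated by Milovic \cite{Mil} and Koymans \cite{Koy} through spins of prime ideals. These results concern the $2$-part of the class group, which is always $\Z/2\Z$ when $p\equiv5\pmod 8$. The residue of $h(-4p)$ modulo $8$ then depends on the order of the \emph{odd} part, and we are not aware of an earlier proof that both residues occur with positive density.

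Matthews \cite{Mat}, proving a conjecture of Loxton, evaluated the quartic Gauss sum modulo $p$ in terms of $\sgn(b)$ and the Jacobi symbol $(|b|/|a|)$. Two of the three quantities in his formula are known to oscillate over primes. For the Gauss sum this is due to Patterson \cite{Pat}, with a stronger bound by David, Dunn, Hamieh, and Lin \cite{DDHL}. For the Jacobi symbol it is due to Friedlander and Iwaniec \cite{FI}. The third quantity is essentially the product of the other two, and those theorems give no information about it.

\subsection{Results}

We prove that the third quantity oscillates as well. Both theorems below are unconditional.

\begin{theorem}[Equidistribution of Gauss's sign]\label{thm:sign}
There is an absolute constant $\delta>0$ with the following property. For $k\geq1$, $a_0,b_0\in\Z$, an interval $I\subset[0,\pi]$, and $x\geq2$, we have
\[
\sum_{\substack{p\leq x,\ p\equiv1\pmod 4\\ (a,|b|)\equiv(a_0,b_0)\pmod{2^k}\\ \arg(a+i|b|)\in I}}\sgn(b)\ll_k x^{1-\delta},
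\]
where $a$ and $b$ are given by \eqref{eq:ab}.
\end{theorem}

\begin{theorem}[Class numbers modulo $8$]\label{thm:class}
For $r\in\{2,6\}$ and $x\geq 2$,
\[
\#\{p\leq x: p\equiv5\pmod 8,\ h(-4p)\equiv r\pmod 8\}=\tfrac12\,\pi(x;8,5)+O(x^{1-\delta}).
\]
\end{theorem}

The constant $\delta$ is effective but very small, and we have not optimized it.

\subsection{The remaining primes}

Our argument does not apply to $p\equiv3\pmod 4$. There is then no quartic character modulo $p$, and we know of no substitute for the formula of Matthews. We prove nothing about $h(-p)$ modulo $4$.

The next section deduces Theorem \ref{thm:class} from Theorem \ref{thm:sign} and outlines the rest of the proof. Sections \ref{sec:jacobi} and \ref{sec:kubota} treat the Jacobi symbol and the Gauss sum separately. Sections \ref{sec:farey} to \ref{sec:corr} bound their correlation, and Section \ref{sec:proof} passes to primes.

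\section{The class number theorem and discussion of the proof}

\subsection{Class numbers modulo 8}

\begin{proof}[Proof of Theorem \ref{thm:class}, assuming Theorem \ref{thm:sign}]
We first recall why \eqref{eq:class} holds for $p\equiv5\pmod 8$. Let $m=(p-1)/4$, and let $n$ be the number of quadratic non-residues in $[1,m]$. Dirichlet's class number formula gives $h(-4p)=2m-4n$. We use the classical congruences \cite{BEW}
\[
\binom{2m}{m}\equiv2a,\qquad a^m\equiv(-1)^{(a-1)/4},\qquad 2^m\equiv(b/a)^{ab/2}\pmod p.
\]
Since $b/a\equiv w_p$, Euler's criterion gives
\[
(-1)^n\equiv(m!)^{2m}\equiv\Big(\frac{w_p}{2a}\Big)^m\equiv(-1)^{(a-1)/4}w_p^{\,m-b/2}\pmod p.
\]
Hence $4n\equiv a-1+2m-b\pmod 8$, which is \eqref{eq:class}.

Now fix $a$ and $|b|$ modulo $8$. By \eqref{eq:class}, one sign of $b$ gives $h(-4p)\equiv2$ and the other gives $h(-4p)\equiv6\pmod 8$. Apply Theorem \ref{thm:sign} with $k=3$ and sum over the classes.
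\end{proof}

\subsection{Discussion of the proof}

This subsection is informal. Let $g(z)$ be the normalized quartic Gauss sum modulo $z=r+is$, and let $\sigma(z)=(s/|r|)$. We need cancellation in $g\sigma$ over Gaussian primes. The function $g\sigma$ is multiplicative up to a Jacobi symbol, so its Type II sums are controlled by the quadratic large sieve. The difficulty is in the Type I sums, and already in
\begin{equation}\label{eq:model}
\sum_{N(z)\leq X}g(z)\sigma(z).
\end{equation}
For $g$ alone one would use metaplectic Eisenstein series, and for $\sigma$ alone the P\'olya--Vinogradov inequality. Neither applies to the product.

We separate the two factors by Jutila's circle method \cite{Jut}, with Gaussian moduli $c$ of norm near $X^{1/2}$. Both factors then have dual sums of length near $X^{1/2}$. After twisting by a character modulo $c$, the root number for $g$ is a product of three Gauss sums, and the root number for $\sigma$ is a product of two. All but one of these cancel, by the Hasse--Davenport relation. The dual variables $n$ and $d$ are therefore coupled by a Kloosterman fraction, with phase $n\overline c\,d^{-1}/c$. Estimating this bilinear form by its operator norm recovers exactly the trivial bound for \eqref{eq:model}.

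To gain a power of $X$ we take factorable moduli $c=\pi\alpha q$, where $\pi$ is a large split prime, $\alpha$ is a small split prime, and $q$ is a slightly smaller rational prime. The use of factorable moduli in Jutila's method is due to Munshi \cite{Mun}. Applying Cauchy--Schwarz with only part of the modulus inside is a device used by Zhang \cite{Zha} and Polymath \cite{Pol}. With $\alpha$ inside, the diagonal terms are small, and the others lie on a hyperbola modulo $\pi$. The rational prime $q$ drops out of the equation of this hyperbola, which a split prime would not do. The average over $q$ thus becomes a direct sum of small matrices, and a sixth moment computation shows that these typically have small norm.

\section{Notation}

\subsection{Gaussian integers}

Let $K=\Q(i)$, $\OO=\Z[i]$, $\lambda=1+i$, and $N(z)=|z|^2$. An element is \emph{primary} if it is $\equiv1\pmod{\lambda^3}$, and $U_\lambda:=1+\lambda^3\OO_\lambda$. A bar always denotes complex conjugation, and inverses of residue classes are written $x^{-1}$. We put $e(x)=e^{2\pi ix}$ and $e[z]=e(\Re z)$. On $\R$ we use $\widehat\Phi(y)=\int\Phi(x)e(-xy)\,dx$, and on $\C$ the same formula with $e[\,\cdot\,]$.

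\subsection{Gauss sums}

For odd $c$, let $\eta_c=(\frac{\cdot}{c})_4$ be the quartic residue symbol. For a character $\chi$ modulo $c$, let $\tau(\chi)=\sum_{x\bmod c}\chi(x)e[x/c]$, and let $\chi_\varpi$ be its component at a prime $\varpi$. For primary $z$ define
\[
g(z):=N(z)^{-1/2}\sum_{x\bmod z}\eta_z(x)e[2x/z],\qquad g^\sharp(z):=\sum_{z=nu^4}g(n)N(u),
\]
where $n$ and $u$ are primary. We have $|g|=\mu^2$, so $\sum_{N(z)\leq Y}|g^\sharp(z)|^2\ll Y$. Moreover
\begin{equation}\label{eq:twisted}
g(wz)=\pm\,\eta_w(z)^2g(w)g(z),
\end{equation}
where the sign depends only on $w,z\pmod 4$ and is $+$ if $w\equiv1\pmod 4$; see \cite[\S3]{DDHL}.

\subsection{Asymptotic inequalities and weights}

We fix an integer $j\geq6$, on which all implied constants may depend. The main parameter is $X$, and $E\geq2$ is an auxiliary one. We write $f\lle f'$ to mean $f\ll_\varepsilon E^{O(1)}X^\varepsilon f'$ for every $\varepsilon>0$, with an absolute exponent of $E$. A quantity is \emph{negligible} if it is $\lle X^{-100}$. A smooth function $W$ on $\C$ is \emph{admissible} if it is supported in $\{\Re z\geq1/E,\ |z|\leq E\}$ and its derivatives of order $l$ are $\ll_l E^l$. We freely replace $E$ by a fixed power of itself. Finally, $n\sim N$ means $N\leq n<2N$, and $\avg$ denotes an average.

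\section{The Jacobi symbol in two variables}\label{sec:jacobi}

\subsection{Two symmetries}

For $0\neq r\in\Z$, let $r_o$ be the odd part of $|r|$. Define
\[
\sigma(r,s):=\sum_{f^2\mid(r_o,s)}f\cdot\leg{s/f^2}{r_o/f^2},\qquad\sigma(0,s):=0,\qquad\sigma(z):=\sigma(\Re z,\Im z).
\]
For $r\neq0$, this vanishes unless $\gcd(r,s)=2^vf^2$ with $f$ odd, in which case $|\sigma(r,s)|=f$. The terms with $f>1$ make $\sigma$ its own Fourier transform.

\begin{lemma}[Poisson summation]\label{lem:poisson}
Let $r\neq0$, and put $\epsilon_r=1$ or $i$ according as $r_o\equiv1$ or $3\pmod 4$. For a Schwartz function $\Phi$ on $\R$,
\[
\sum_s\sigma(r,s)\Phi(s)=\frac{\epsilon_r}{\sqrt{r_o}}\sum_n\sigma(r,n)\widehat\Phi\Big(\frac n{r_o}\Big).
\]
\end{lemma}

\begin{proof}
We must show that $\sum_{s\bmod r}\sigma(r,s)e(ns/r)=\epsilon_r\sqrt r\,\sigma(r,n)$ for odd $r>0$. By the Chinese remainder theorem and quadratic reciprocity, we may take $r=p^k$. The left side is then $\sum_{2i\leq k}p^iG_{k-2i}$, where $G_l=\sum^*_{s\bmod p^l}(\frac sp)^le(ns/p^l)$.

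If $l$ is odd, then $G_l=0$ unless $p^{l-1}\,\|\,n$, when $G_l=\epsilon_pp^{l-1/2}(\frac{np^{1-l}}p)$. This proves the claim for odd $k$. If $k$ is even, the $G_l$ are Ramanujan sums and the sum telescopes. With $v=\min(v_p(n),k)$, it equals $p^{(k+v)/2}$ for even $v$ and $0$ for odd $v$, as required.
\end{proof}

The second symmetry is Kubota's splitting of the metaplectic cocycle \cite{Kub}, written out for this situation. Here $(\cdot,\cdot)_p$ is the quadratic Hilbert symbol.

\begin{lemma}[Change of basis]\label{lem:basis}
Let $a,b,c,d\in\Z$ with $ad-bc=1$ and $c\neq0$, and put $(r',s')=(dr+cs,br+as)$. If $rr'\neq0$, then
\[
\sigma(r,s)=\leg d{c_o}H_2H_\infty\,\sigma(r',s'),\qquad H_p:=(r,r')_p(r,c)_p(r',-c)_p.
\]
\end{lemma}

\begin{proof}
We may assume that $\gcd(r,s)$ is a power of $2$. For odd $p$ put $k_p=(\frac sp)^{v_p(r)}(\frac{s'}p)^{v_p(r')}$, so that $\sigma(r,s)\sigma(r',s')=\prod k_p$. By the product formula, it suffices to show that $k_p=H_p$ for $p\nmid c$, and $k_p=(d,c)_pH_p$ for $p\mid c$.

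Let $p\nmid c$, and note that $cs=r'-dr$ and $cs'=ar'-r$. Then $k_p=(r,cr')_p$ if $p\mid r$, and $k_p=(r',-cr)_p$ if $p\mid r'$, and otherwise $k_p=1$. Each value agrees with $H_p$. If $p\mid c$ and $p\nmid r$, then $r'\equiv dr$, so $k_p=1$ and $H_p=(d,c)_p$. If $p\mid(c,r)$, then $k_p=(r,s)_p(r',ds)_p$, and the claim follows by expanding the Steinberg relation $(dr/r',cs/r')_p=1$.
\end{proof}

\subsection{A fourth moment}

For $\phi:\Z^2\to\C$, let $\|\phi\|$ denote the $L^4$-norm of its Fourier series on $(\R/\Z)^2$. This norm is invariant under $\operatorname{GL}_2(\Z)$. It grows by at most a bounded factor when $\phi$ is multiplied by any of the following:
\begin{itemize}
\item the indicator of a coset of a subgroup;
\item the Fourier transform of a measure of bounded mass;
\item a function of bounded variation of an integral linear form (by the theorem of M.~Riesz).
\end{itemize}

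\begin{prop}[Fourth moment of $\sigma$]\label{prop:L4}
For $1\leq R\leq S$ and $\varepsilon>0$,
\[
U(R,S):=\big\|\sigma\cdot\mathbf 1_{|r|\leq R,\,|s|\leq S}\big\|^4\ll_\varepsilon(RS)^\varepsilon RS^3.
\]
\end{prop}

\begin{proof}
We have $\sum\sigma^2\ll RS$ on the box, so the bound holds with $\varepsilon=1$. It suffices to show that if it holds with an exponent $\gamma$, then it holds with any exponent greater than $\gamma/2$.

At the cost of logarithms, we may restrict $r$ to an odd class modulo $4$ with $r\sim R$, and assume that $R$ is large. We may also replace the cutoff in $s$ by $V(s/S)$, where $V\geq1$ on $[-1,1]$ and $\widehat V$ is smooth and supported there. By Lemma \ref{lem:poisson}, the Fourier series at $(\theta_1,\theta)$ has absolute value $SR^{-1/2}|\sum_{r,n}\phi_\theta(r,n)e(\theta_1r)|$, where
\[
\phi_\theta(r,n)=(R/r)^{1/2}\sigma(r,n)\widehat V\big(S(n/r-\theta)\big)
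\]
for $r$ in our range. On the support we have $|n-\theta r|\leq2R/S\leq 2$, so $r_1+r_2=r_3+r_4$ forces $|n_1+n_2-n_3-n_4|\leq8$. Each value of the last expression contributes at most $\|\phi_\theta\|^4$ to the integral over $\theta_1$. We therefore have to bound
\begin{equation}\label{eq:L4step}
S^4R^{-2}\int_0^1\|\phi_\theta\|^4\,d\theta.
\end{equation}

Give an integral form $\ell=ar-bn$ the norm $|\ell|=R|a-b\theta|+|b|R/S$, so that $|\ell(r,n)|\leq2|\ell|$ on the support. Put $M=R^2/S$. By reduction theory there is a basis $\ell_1,\ell_2$ of determinant $1$ in which $\rho:=|\ell_1|\ll\sqrt M$ is minimal and $|\ell_2|\asymp M/\rho$. Since $M\leq R$, the form $\ell_1$ has $b\neq0$, so $\rho\geq R/S$. Summing over $b$, the set of $\theta$ with $\rho\leq t$ has measure $\ll(tS/R)(t/R)=t^2/M$.

Points with $\ell_1\neq0$ occur only if $\rho\geq1/2$. To them we apply Lemma \ref{lem:basis} with $(r',s')=(\ell_1,\ell_2)$. The factor $H_2H_\infty$ is constant once we fix the sign and the $2$-adic valuation of $\ell_1$, and the odd parts of $r$ and $\ell_1$ modulo $8$. Up to logarithms, these points thus contribute
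\[
\ll U(2|\ell_1|,2|\ell_2|)\ll M^{3+\gamma}\rho^{-2}
\]
to $\|\phi_\theta\|^4$. The integral of this over $\theta$ is $\ll M^{2+\gamma+\varepsilon}$.

The points with $\ell_1=0$ are $k(b,a)$ with $0<|k|\ll k_0:=\min(R,M/\rho)$. There $|\sigma|=f$ if $|k|=2^vf^2$, and $\sigma=0$ otherwise. Counting solutions of $f_1^2+f_2^2=f_3^2+f_4^2$ shows that they contribute $\ll k_0^{3+\varepsilon}\ll R^{1+\varepsilon}(M/\rho)^2$. The integral of this is $\ll S^\varepsilon RM$.

Hence \eqref{eq:L4step} is $\ll S^\varepsilon(R^2S^2M^\gamma+RS^3)$. Since $M\leq(RS)^{1/2}$, the result follows.
\end{proof}

\section{Dirichlet series for quartic Gauss sums}\label{sec:kubota}

Let $\mathfrak m$ be primary and squarefree, and let $\chi$ be any character modulo $\mathfrak m$. Let $\omega$ be a character of $U_\lambda$ modulo $2^j$ with $\omega^4\neq1$, and let $k\in\Z$. Put $\Omega(n)=\chi(n)\omega(n)(n/|n|)^k$ and
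\[
Z(s,\Omega)=\sum_ng^\sharp(n)\Omega(n)N(n)^{-1/2-s},\qquad L(s,\Omega^4)=\sum_n\Omega(n)^4N(n)^{-s},
\]
where $n$ runs over primary integers coprime to $\mathfrak m$. The functional equation of $Z$ is due to Kubota \cite{Kub}, Kazhdan and Patterson \cite{KP}, and Eckhardt and Patterson \cite{EP}. We need its precise dependence on $\chi$, so we derive it from the general theory of Eisenstein series. Below, $\nu_\varpi$ is one of $\eta_\varpi$ and $\overline\eta_\varpi$. Which one depends on the normalization of the Hilbert symbol, and will not matter.

\begin{lemma}[Functional equation]\label{lem:FE}
The function $Z(s,\Omega)$ is entire, with polynomial growth in vertical strips. For $\Re s\leq0$ it is a sum of $O(2^{\#\{\varpi\mid\mathfrak m\}})$ terms
\[
\beta(s)\prod_{\varpi\mid\mathfrak m}\beta_\varpi(s)\cdot Z(-s,\Omega'),\qquad\Omega'(n)=\chi'(n)\omega'(n)(n/|n|)^{-k},\quad\omega'^4=\overline\omega^4.
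\]
The coefficients are holomorphic there, and $\beta(s)\ll(1+|k|+|s|)^{-6\Re s}$ in vertical strips. Put $p=N(\varpi)$.
\begin{enumerate}
\item[(a)] If $\chi_\varpi^4\neq1$, then $\chi'_\varpi=\overline\chi_\varpi\eta_\varpi\overline\nu_\varpi$ and $|\beta_\varpi(s)|=p^{-3\Re s}$.
\item[(b)] If $\chi_\varpi^4=1$, then $\chi'_\varpi$ is a power of $\eta_\varpi$. Either $\beta_\varpi(s)\ll p^{-1/2-3\Re s}$, or there is $v\in\{0,-1,-2,-3\}$ such that $\chi'_\varpi=\eta_\varpi^v$ and $\beta_\varpi(s)\ll p^{v\Re s}$.
\item[(c)] Let $c\mid\mathfrak m$ be a product of primes as in \textup{(a)}. As a function of $\chi_c$, the product $\beta\prod\beta_\varpi$ is
\[
N(c)^{-1}\tau(\chi_c^4)\,\tau(\overline\chi_c\overline\nu_c)\sum_\kappa t_\kappa\chi_c(\kappa).
\]
Here $\kappa\in K^\times$ is composed of primes dividing $2\mathfrak m/c$, and $\sum|t_\kappa|\ll_\varepsilon N(\mathfrak m)^\varepsilon$ on $\Re s=0$, with a majorant independent of $c$.
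\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Eisenstein series.} Let $S$ consist of $\infty$, $\lambda$, and the primes dividing $\mathfrak m$. On $K_S=\prod_{v\in S}K_v$, let $|\cdot|_S$ be the module and $(\cdot,\cdot)$ the quartic Hilbert symbol. Let $\psi$ be the character of $K_S/\OO_S$ with archimedean component $e[2\,\cdot\,]$, and give $K_S/\OO_S$ volume $1$. We have
\[
K_S^\times=\mathcal U\times\OO_S^\times,\qquad\mathcal U:=\C^\times\times U_\lambda\times\prod_{\varpi\mid\mathfrak m}\OO_\varpi^\times.
\]
We view $\Omega$ as a character of $K_S^\times$ that is trivial on $\OO_S^\times$. Kubota's cocycle defines a fourfold cover of $\SL_2(K_S)$, and the symbol $(\frac dc)_4$ of the bottom row splits it over $\SL_2(\OO_S)$.

Write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $w(c)=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. Let $f$ be a genuine function on the cover that is left invariant under every $n(x)$ and transforms under $\operatorname{diag}(t^4,t^{-4})$ by $\Omega(t)^{-4}|t|_S^{4+4s}$. Put
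\[
\Phi_f(c)=|c|_S\int f(w(c)n(x))\overline\psi(x)\,dx,\qquad Mf(h)=\int f(w(1)n(x)h)\,dx.
\]
Then $\Phi_f(ct^4)=\Omega(t)^4|t|_S^{-4s}\Phi_f(c)$. Every function with this property arises, as one sees from $f$ supported on the big cell. These functions form a finite-dimensional space, so $f$ may also be taken finite under a maximal compact subgroup.

Let $\mathcal E(f)$ be the sum of $f(\gamma\,\cdot)$ over $\SL_2(\OO_S)$, modulo the upper triangular matrices whose diagonal entries are fourth powers. By the Bruhat decomposition, its $\psi$-th Fourier coefficient at the identity is
\[
\sum_{u\in\OO_S^\times/\OO_S^{\times4}}\ \sum_n\eta_n(u)g(n)N(n)^{-1/2}\Phi_f(un).
\]
In the constant term only moduli that are fourth powers up to units survive, and they produce the factor $L(4s,\Omega^4)/L(1+4s,\Omega^4)$ in front of $Mf$. We now quote the general theory \cite[Chapter II]{KP}, \cite[Chapter IV]{MW}, \cite{EP}. The series $\mathcal E(f)$ continues to a meromorphic function of finite order. It is holomorphic on $\Re s=0$, its poles in $\Re s>0$ are poles of the constant term, and
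\[
L(1+4s,\Omega^4)\,\mathcal E(f)=L(4s,\Omega^4)\,\mathcal E(Mf).
\]
Since $\omega^4\neq1$, there are no poles in $\Re s\geq0$.

\smallskip
\noindent\textbf{Step 2: the intertwining operator.} With $y=cx$ we have
\[
w(1)n(x)w(c)=n(-1/x)\,w(y)\,n(-1/cy),
\]
and the cocycle in this product is $(y,y/c)^{\pm1}=(-c,y)^{\pm1}$. Hence
\[
\Phi_{Mf}(c)=\int(-c,y)^{\pm1}\overline\psi\Big(\frac1{cy}\Big)\Phi_f(y)\frac{dy}{|y|_S}.
\]
Choose $\Phi_f=\Omega|\cdot|_S^{-s}$ on $\mathcal U\OO_S^{\times4}$, and $\Phi_f=0$ elsewhere. Comparing Fourier coefficients gives
\begin{equation}\label{eq:FEraw}
Z(s,\Omega)=L(4s,\Omega^4)\sum_n\frac{g(n)}{N(n)^{1/2}}\sum_{u\in\OO_S^\times}\eta_n(u)I(un),
\end{equation}
where
\[
I(c)=\int_{\mathcal U}(-c,y)^{\pm1}\overline\psi\Big(\frac1{cy}\Big)\Omega(y)|y|_S^{-s}\frac{dy}{|y|_S}=I_\infty(c)I_\lambda(c)\prod_\varpi I_\varpi(c).
\]
The sum over $u$ is first evaluated for $\Re s>0$ and continued analytically. The sum over $n$ then converges for $\Re s<-1/2$.

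\smallskip
\noindent\textbf{Step 3: the local integrals.} Up to a bounded constant,
\[
I_\infty(c)=\Big(\frac c{|c|}\Big)^{-k}N(c)^s(2\pi)^{-2s}\frac{\Gamma(s+|k|/2)}{\Gamma(1-s+|k|/2)}.
\]
The character $\omega\cdot(-c,\cdot)^{\pm1}$ is never trivial on $U_\lambda$, so $I_\lambda(c)=0$ unless $v_\lambda(c)=O(1)$. Also $I_\lambda(cn^4)=\overline\omega(n)^4I_\lambda(c)$. Thus $I_\lambda(un)$ is a bounded combination of characters $\omega'(n)$ with $\omega'^4=\overline\omega^4$.

At $\varpi\mid\mathfrak m$, put $v=v_\varpi(c)$. The Hilbert symbol equals $\nu_\varpi(y)^v$. If $\chi_\varpi\nu_\varpi^v\neq1$, then $I_\varpi(c)=0$ unless $v=1$, when
\[
I_\varpi(c)=p^{-1}\tau(\overline\chi_\varpi\overline\nu_\varpi)\cdot(\overline\chi_\varpi\overline\nu_\varpi)(c/2\varpi).
\]
If $\chi_\varpi\nu_\varpi^v=1$, then $I_\varpi(c)$ is $1-1/p$ for $v\leq0$, is $-1/p$ for $v=1$, and vanishes for $v>1$. By reciprocity, the factor $\eta_n(u)$ contributes $\eta_\varpi(n)^v$ and a character of $U_\lambda$ of order dividing $4$.

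\smallskip
\noindent\textbf{Step 4: conclusion.} Apply Hecke's functional equation to $L(4s,\Omega^4)$ in \eqref{eq:FEraw}. The resulting factor $L(1-4s,\overline\Omega{}^4)$ turns $g$ into $g^\sharp$. The gamma factors combine to
\[
\frac{\Gamma(1-4s+2|k|)\,\Gamma(s+|k|/2)}{\Gamma(4s+2|k|)\,\Gamma(1-s+|k|/2)},
\]
which is holomorphic for $\Re s\leq0$ and satisfies the bound stated for $\beta$. If $\chi_\varpi^4\neq1$, only $v=1$ occurs. The conductor of $\Omega^4$ contributes $p^{-4s}\tau(\chi_\varpi^4)$ and $I_\infty$ contributes $p^s$, which gives (a).

If $\chi_\varpi^4=1$, let $\zeta$ be the value at $\varpi$ of the primitive character inducing $\Omega^4$. The missing Euler factors contribute $(1-\zeta p^{-4s})/(1-\overline\zeta p^{4s-1})$. The term $v=1$ gives the first alternative in (b). The terms with $v\leq0$ lie in one class modulo $4$ and form a geometric series of ratio $\zeta p^{-4s}$. Summing it cancels the numerator above, and gives the second alternative.

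For (c), combine the local Gauss sums by the Chinese remainder theorem, and expand the denominators $1-\overline\zeta p^{4s-1}$ into geometric series. Finally, each $Z(-s,\Omega')$ is holomorphic for $\Re s\leq0$, so $Z$ is entire. Polynomial growth follows from the Phragm\'en--Lindel\"of principle.
\end{proof}

\section{Fourier transforms at Farey fractions}\label{sec:farey}

\subsection{The sequences and the moduli}

Let $\pm z_0$ be primary with $N(z_0)\leq E$, and let $\xi$ be a character modulo a squarefree divisor of $z_0$. Let $\omega$ be as in Section \ref{sec:kubota}, and let $W,W_0$ be admissible. Define
\begin{align*}
\cA(z)&:=g^\sharp(n)\xi(n)\omega(n)W(z/\sqrt X)\quad\text{if $z=z_0n$ with $n$ primary},\\
\cB(z)&:=\sigma(z)e(2^{-j}\Im z)W_0(z/\sqrt X)\quad\text{if $\Re z$ is odd},
\end{align*}
and let both vanish otherwise. For $\theta\in\C/\OO$, put $\widehat\cA(\theta)=\sum\cA(z)e[-\theta z]$ and $\widehat\cB(\theta)=\sum\cB(z)e[\theta z]$. By Parseval's identity and Proposition \ref{prop:L4},
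\begin{equation}\label{eq:norms}
\|\widehat\cA\|_2\lle X^{1/2},\qquad\|\widehat\cB\|_4\lle X^{1/2}.
\end{equation}

We choose parameters by
\[
Q=X^{1/1000},\qquad A=Q^{14/13},\qquad T=Q^{1/26},\qquad P^2A^2Q^3=XT,
\]
and assume that $E<Q$. Our moduli are $c=\pi\alpha q$. Here $\pi,\alpha\equiv1\pmod{2^j}$ are Gaussian primes of degree one with $N(\pi)\sim P$ and $N(\alpha)\sim A$, and $q\sim Q$ is a rational prime with $q\equiv-1\pmod{2^j}$. The number of reduced fractions $f/c$ in $\C/\OO$ is
\[
F:=\sum_c\varphi(c)\asymp XT(\log X)^{-3}.
\]
The lengths of the two dual sums will be
\[
N_1:=PAQ^3T\asymp N(c)^3/X,\qquad N_2:=PAQT\asymp N(\pi\alpha)^3q^4/X.
\]

Call $\chi\pmod c$ \emph{generic} if $\chi_\pi^4\neq1$, $\chi_\alpha^4\neq1$, and $\chi_q^2$ is non-trivial on $\mathbb F_q^\times$. The last condition implies $\chi_q^4\neq1$, since $\mathbb F_q^\times$ consists of fourth powers in $\OO/q$. Call a reduced residue $f\pmod c$ \emph{good} if $q\nmid\Im(\overline{\pi\alpha}f)$. All but a proportion $1/(q+1)$ of the residues are good.

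\subsection{The dual sum for the Jacobi symbol}

Put $D_0=N(\pi\alpha)q$ and
\[
G(\chi):=\sum_{t\in\Z/D_0\Z}\overline\chi(t)\leg t{D_0}e\Big(\frac{4^{-j}t}{D_0}\Big).
\]
For generic $\chi$ this is a primitive Gauss sum, so $|G(\chi)|=\sqrt{D_0}$.

\begin{prop}[Summation formula for $\sigma$]\label{prop:dualB}
For generic $\chi$ we have, up to a negligible error,
\[
\sum_{f\text{ good}}\chi(f)\widehat\cB(f/c)=\sqrt{XN(c)}\ \frac{G(\chi)}{\sqrt{D_0}}\sum_{d\text{ good}}b_d\chi(d).
\]
The coefficients $b_d$ are independent of $\chi$ and supported on $d\in\OO$ with $N(d)\lle N_2$. For fixed $\pi,\alpha$ they extend to smooth functions of real $q\sim Q$. Both $b_d$ and $q\,\partial b_d/\partial q$ satisfy
\begin{equation}\label{eq:bnorm}
\sum_d|b_d|^\varrho\lle N_2^{1-\varrho/2}\qquad\text{for }\varrho\in\{2,\tfrac{12}5\}.
\end{equation}
\end{prop}

\begin{proof}
Put $L=\sqrt X$, $D=2^jD_0$, and $R=D^2/L$. Write $\overline{\pi\alpha}f=y_1-iy_2$. The additive characters in $\widehat\cB(f/c)$ combine to $e((x_1r+x_2s)/D)$, where
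\[
x_1=2^jy_1,\qquad x_2=2^jy_2+D_0.
\]
Since $f$ is good, $(x_2,D)=1$. Fix an integer $x'\equiv x_2^{-1}\pmod D$, and note that $x_2\equiv D_0\equiv-1\pmod{2^j}$.

\smallskip
\noindent\textbf{Step 1: two Poisson summations.} Let $W_1(x,y)=\int W_0(x+it)e(-yt)\,dt$. Lemma \ref{lem:poisson} in $s$ gives
\[
\widehat\cB(f/c)=L\sum_{r\text{ odd}}\sum_n\frac{\epsilon_r\sigma(r,n)}{\sqrt r}\,e\Big(\frac{x_1r}D\Big)W_1\Big(\frac rL,\frac{Lu}{Dr}\Big),\qquad u:=Dn-x_2r.
\]
Define $t$ by $r=-x'u-Dt$. Then $(r,n)\mapsto(u,t)$ lies in $\SL_2(\Z)$, and $r$ is odd exactly when $u$ is. We have $r>0$ and $r\equiv u\pmod 8$. So Lemma \ref{lem:basis} shows that $\epsilon_r\sigma(r,n)$ equals $(\frac{y_2}{D_0})\sigma(u,t)$ times a fixed function of $u\bmod8$ and $\sgn u$. Apply Lemma \ref{lem:poisson} in $t$, with dual variable $k\sgn u$. The result is
\begin{multline}\label{eq:twoP}
\widehat\cB(f/c)=\frac{L^{3/2}}D\leg{y_2}{D_0}\sum_ke\Big(\frac{kx'}D\Big)\\
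\times\sum_{u\text{ odd}}\frac{\epsilon(u)\sigma(u,k)}{\sqrt{|u|}}\,e\Big(-\frac{x_1x'u}D\Big)W_2\Big(\frac{kL}{Du},\frac uD\Big).
\end{multline}
Here $\epsilon(u)$ is a fixed unimodular function of $u\bmod 8$ and $\sgn u$, and
\[
W_2(\mu,y):=\int x^{-1/2}W_1(x,y/x)e(\mu x)\,dx
\]
is a Schwartz function.

Replacing $f$ by a rational multiple does not change $x_1x'\bmod D$, and hence does not change the sum over $u$. Moreover
\[
e(kx'/D)=e(k/2^j)\,e(4^{-j}ky_2^{-1}/D_0).
\]
If a prime $\ell$ divides $(k,D_0)$, the $k$-th term of \eqref{eq:twoP} therefore transforms under $(\Z/\ell)^\times$ by the Legendre symbol. A generic $\chi$ does not restrict to that symbol, and the good residues are stable under this action. So these terms, including $k=0$, disappear from the sum over $f$.

\smallskip
\noindent\textbf{Step 2: the third Poisson summation.} Let $(k,D_0)=1$ and $k=\pm2^vk_o$. By reciprocity, $\sigma(u,k)=(u,k)_2(u,k)_\infty\sigma(k,u)$. Separate the two signs of $u$, and expand the dependence on $u\bmod8$ into characters $e(lu/8)$. Lemma \ref{lem:poisson} turns the sum over $u$ into a bounded combination of the sums
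\[
\sqrt{D/k_o}\ \sum_m\sigma(k,m)W_3^\pm\Big(\frac kR,\frac wk\Big),\qquad w:=\frac k{k_o}Dm-\frac{lkD}8+x_1x'k,
\]
where
\[
W_3^\pm(\mu,\beta):=\int_{\pm y>0}|y|^{-1/2}W_2(\mu/y,y)e(-\beta y)\,dy.
\]
The integrand is a Schwartz function of $y$, because $\mu\neq0$. As $m$ varies, $w$ runs over the integers with
\[
w\equiv ky_1y_2^{-1}\pmod{D_0},\qquad w\equiv-2^{j-3}lkD_0\pmod{2^{v+j}}.
\]
The second condition does not depend on $c$ or $f$, and it implies $2^v\mid w$. Since $w\equiv\pm2^vDm\pmod{k_o}$, reciprocity shows that $\sigma(k,m)$ is $(\frac k{D_0})\sigma(k,w)$ times a sign depending only on $k$.

Put $t\equiv ky_2^{-1}\pmod{D_0}$. The first condition says that $w-ik\equiv t\,\overline{\pi\alpha}f\pmod{D_0}$. Equivalently, $w-ik=\overline{\pi\alpha}\,d$ with $d\equiv tf\pmod c$. So the remaining part of \eqref{eq:twoP} is
\[
\frac{L^{3/2}}{\sqrt D}\sum_{t\in\Z/D_0\Z}\leg t{D_0}e\Big(\frac{4^{-j}t}{D_0}\Big)\sum_{d\equiv tf\pmod c}B(\overline{\pi\alpha}\,d).
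\]
Here $B(w-ik)$ is $k_o^{-1/2}\sigma(k,w)\mathbf 1_{2^v\mid w}$ times a combination of $W_3^\pm(k/R,w/k)$, with bounded coefficients depending only on $k$ and $w$. Summing against $\chi(f)$ gives the stated formula, with
\[
b_d=2^{-j/2}(L/N(c))^{1/2}B(\overline{\pi\alpha}\,d)\,\mathbf 1_{(d,\pi\alpha)=1}.
\]

\smallskip
\noindent\textbf{Step 3: the size of the coefficients.} Split the integral defining $W_3^\pm$ dyadically and integrate by parts. For every $l\geq0$ this gives
\[
W_3^\pm(\mu,\beta)\ll_lE^{O(1)}(1+|\beta|)^{-1/2}\big(1+E^{-O(1)}(|\mu|+|\mu\beta|)\big)^{-l},
\]
and the same bound holds for $\mu\,\partial_\mu W_3^\pm$. We may thus truncate at $N(d)\lle R^2/N(\pi\alpha)\asymp N_2$.

Let $h$ be the largest rational integer dividing $d$. If $(d,\pi\alpha)=1$, then $h=\gcd(k,w)$. Hence $b_d=0$ unless $h$ is a power of $2$ times a square, and then
\[
|b_d|^2\lle\frac L{N(c)}\cdot\frac h{|w-ik|}\asymp\frac h{\sqrt{N_2}\,|d|}.
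\]
The same holds for $q\,\partial b_d/\partial q$. Therefore $\sum|b_d|^\varrho\lle N_2^{1-\varrho/2}\sum_hh^{\varrho/2-2}$. The last sum, taken over the permitted $h$, converges for $\varrho<3$.
\end{proof}

\subsection{The dual sum for the Gauss sums}

Consider
\[
S=\sum_ng^\sharp(n)(\chi\xi\omega)(n)W'(n/\sqrt Y),
\]
where $\chi$ is any character modulo $c$, $W'$ is a rotation of an admissible weight, and $Y\leq X$. Expand $W'$ by Fourier series in $\arg n$ and Mellin inversion in $N(n)$. Shift the contour far to the left and apply Lemma \ref{lem:FE}. With a negligible error, each dual series can be truncated at $N(n)\lle N(c)^3/Y$. We then move the finite sums back to $\Re s=0$. This expresses $S/\sqrt Y$ as an integral, of total mass $\lle1$, of sums
\begin{equation}\label{eq:dualgeneral}
\sum_{N(n)\lle N(c)^3/Y}a_n\chi'(n),\qquad|a_n|\leq|g^\sharp(n)|N(n)^{-1/2}.
\end{equation}
The $a_n$ do not depend on $c$ or $\chi$, and $\sum|a_n|^2\lle1$. In particular, Lemma \ref{lem:FE}(a) and (c) give the following for generic $\chi$, up to a negligible error:
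\begin{equation}\label{eq:dualA}
\sum_z\cA(z)\chi(z)=\sqrt X\ \frac{\tau(\chi^4)\tau(\overline\chi\,\overline\nu_c)}{N(c)}\int\epsilon_c\,\chi(\kappa)\sum_{N(n)\lle N_1}a_n(\overline\chi\eta_c\overline\nu_c)(n).
\end{equation}
The integral has total mass $\lle1$. For each value of the variable of integration, $|\epsilon_c|\leq1$ is independent of $\chi$, while $a_n$ and $\kappa$ are independent of both $c$ and $\chi$. The element $\kappa$ is composed of primes dividing $2z_0$.

\subsection{\texorpdfstring{$L^2$}{L2}-bounds}

Expand $f\mapsto\widehat\cA(f/c)$ into characters of $(\OO/c)^\times$, and let $\widehat\cA_{\rm gen}(f/c)$ be the part coming from generic characters.

\begin{prop}[Second moment at Farey fractions]\label{prop:second}
We have
\[
\sum_c\sideset{}{^*}\sum_{f\bmod c}|\widehat\cA(f/c)|^2\lle FX,\qquad\sum_c\sideset{}{^*}\sum_{f\bmod c}|(\widehat\cA-\widehat\cA_{\rm gen})(f/c)|^2\lle FXQ^{-1/13}.
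\]
\end{prop}

\begin{proof}
Fix $\alpha$ and $q$. The fractions $f/c$ are then $\gg X^{-1/2}$ apart, and the terms with $\alpha^4\mid z$ or $q^4\mid z$ satisfy $\sum|\cA(z)|^2\lle X/A^2$. By the large sieve \cite{Hux}, their total contribution is $\lle AQ\cdot X^2/A^2\lle FXQ^{-1/13}$. We discard them. The remaining $z$ have valuation $0$ or $1$ at each prime dividing $c$.

Let $M(\chi)$ be the contribution of the component $\chi$ to the sum over $f$. Evaluating Gauss and Ramanujan sums gives
\[
M(\chi)\ll\sum_{c_0}N(c_0)\Big|\sum_{(z,c)=1}\cA(c_0z)\chi(z)\Big|^2,
\]
where $c_0$ runs over primary products of primes at which $\chi$ is trivial. By \eqref{eq:twisted}, the inner sum is a sum $S$ as above, with character $\chi\eta_{c_0}^2$ and $Y=X/N(z_0c_0)$. We claim that for fixed $\alpha,q,\chi_\alpha,\chi_q$,
\begin{equation}\label{eq:claims}
\sum_\pi\sum_{\chi_\pi^4\neq1}M(\chi)\lle P^2X,\qquad\sum_\pi\sum_{\chi_\pi^4=1}M(\chi)\lle X^{7/4}.
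\end{equation}
This suffices. Indeed, there are $O(A^2Q^3)$ choices of the fixed data, only $O(A^2Q^2)$ of them are non-generic, and $X^{7/4}\leq P^2X/Q$.

If $\pi\mid c_0$, then $\chi_\pi$ is trivial. The quadratic large sieve over $\Q(i)$ \cite{GL} has constant $\lle P+Y$, so these terms contribute $\lle X(P+X/P)\leq X^{7/4}$.

If $\pi\nmid c_0$, the sums \eqref{eq:dualgeneral} have length $\lle N:=N_1AQ^2\leq X^{0.51}$. For $\chi_\pi^4\neq1$, the characters $\chi'_\pi$ are primitive and distinct. The multiplicative large sieve \cite{Hux}, with constant $\lle P^2+N$, gives the first bound in \eqref{eq:claims}.

For $\chi_\pi^4=1$ we use Lemma \ref{lem:FE}(b). In the first alternative the coefficient is $\ll P^{-1/2}$. In the second alternative with $v\geq-2$, the dual sum may be truncated at $N(n)\lle N/P$. In both cases the trivial bound gives a total $\lle XN$. If $v=-3$, then $\chi'_\pi=\eta_\pi$. The quartic large sieve \cite[Theorem 1.3]{BGL} has constant $\lle P+N+(PN)^{2/3}\ll X^{3/4}$, which completes the proof of \eqref{eq:claims}. The quadratic and quartic large sieves require squarefree variables, so in using them we fix the fourth power in the definition of $g^\sharp$ and sum over it trivially.
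\end{proof}

\section{Bilinear forms}\label{sec:bilinear}

\subsection{The kernel}

Fix $\kappa$ as in \eqref{eq:dualA}. For generic $\chi$, the number
\[
\epsilon(\chi):=\chi(-\kappa)\,\frac{\tau(\overline\chi)\,\tau(\chi^4)\,\tau(\overline\chi\,\overline\nu_c)\,G(\chi)}{N(c)^{3/2}D_0^{1/2}}
\]
has absolute value $1$. Define
\[
K_c(n,d):=\frac{\mathbf 1_{d\text{ good}}}{\varphi(c)}\sum_{\chi\text{ generic}}\epsilon(\chi)\chi(d)(\overline\chi\eta_c\overline\nu_c)(n).
\]

\begin{lemma}[Local kernels]\label{lem:kernel}
Up to a unimodular constant, $K_c=K_\pi K_\alpha K_q$, where each $K_\varpi(n,d)$ is a matrix on $\OO/\varpi$ of operator norm at most $1$. We have $\sum_nK_\alpha(n,d)=0$ and $\sum_dK_q(n,d)=0$. For $\varpi\in\{\pi,\alpha\}$, $p=N(\varpi)$, and $\varpi\nmid d$,
\begin{equation}\label{eq:kernel}
K_\varpi(n,d)=\frac{\overline\eta_\varpi(n)\nu_\varpi(x_\varpi d)}{\sqrt p}\,e\Big[\frac{n(x_\varpi d)^{-1}}\varpi\Big]+\frac1p\sum_{\chi^4=1}t_\chi\,\chi(d)(\overline\chi\eta_\varpi\overline\nu_\varpi)(n),
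\end{equation}
where $x_\varpi$ is a unit and $t_\chi\ll1$. Moreover $x_\pi^{-1}=\kappa_\pi\overline\alpha(\alpha q)^{-1}$, with $\kappa_\pi$ independent of $\alpha$ and $q$.
\end{lemma}

\begin{proof}
The generic characters form a product set, and $\epsilon(\chi)$ factors by the Chinese remainder theorem. We put the condition that $d$ is good into $K_q$. The bound for the norms follows from orthogonality. The sum over $n$ vanishes because $\overline\chi_\alpha\eta_\alpha\overline\nu_\alpha\neq1$. The sum over $d$ vanishes because $\chi_q$ is non-trivial on $\mathbb F_q^\times$, which preserves the good residues.

At a prime $\varpi$ of degree one we have $\OO/\varpi=\Z/p$ and $e(t/p)=e[2t\overline\varpi^{-1}/\varpi]$. Up to a unimodular constant, the local factor of $\epsilon(\chi)$ is therefore
\[
p^{-2}\chi(x)\,\tau(\overline\chi)\tau(\chi^4)\tau(\overline\chi\,\overline\nu)\tau(\overline\chi\nu^2)
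\]
for some unit $x$. For $\varpi=\pi$, the four Gauss sums contribute the factors $(\alpha q)^{-1}$, $(\alpha q)^4$, $(\alpha q)^{-1}$, and $(\alpha\overline\alpha q)^{-1}$ to $x$. Their product is $\alpha q/\overline\alpha$, and the other factors of $x$ do not involve $\alpha$ or $q$.

By the Hasse--Davenport product relation \cite{BEW}, $\tau(\chi^4)$ is a unimodular constant times $p^{-3/2}\chi(4)^4\prod_{i=0}^3\tau(\chi\nu^i)$. Three of these Gauss sums cancel, and the local factor becomes $p^{-1/2}\chi(x_\varpi)\tau(\chi\overline\nu)$ with $x_\varpi=\pm4^4x$. Now use
\[
\frac1{p-1}\sum_\chi\tau(\chi\overline\nu)\chi(y)=\nu(y)e[y^{-1}/\varpi]
\]
with $y=x_\varpi d/n$, and subtract the four characters with $\chi^4=1$. Since $\eta\overline\nu^2=\overline\eta$, this gives \eqref{eq:kernel}.
\end{proof}

\subsection{The average over the small primes}

\begin{prop}[Bilinear estimate]\label{prop:bilinear}
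Fix $\pi$, and let $|\epsilon_{\alpha,q}|\leq1$. Let $a_n$ be supported on $N(n)\lle N_1$, with $\sum|a_n|^2\lle1$. For each $\alpha$, let $b_d^\alpha$ be supported on $N(d)\lle N_2$ and satisfy \eqref{eq:bnorm}. Then
\[
\avg_{\alpha,q}\epsilon_{\alpha,q}\sum_{n,d}a_nb_d^\alpha K_c(n,d)\lle Q^{-5/312}.
\]
\end{prop}

\begin{proof}
Put $p=N(\pi)$. We may assume that $b_d^\alpha=0$ when $\pi\mid d$. Insert \eqref{eq:kernel} for $K_\pi$, treat its five terms separately, and absorb the characters modulo $\pi$ into $a_n$, $b_d^\alpha$, and $\epsilon_{\alpha,q}$. Let $\Phi_{\alpha,q}(n)$ denote the resulting sum over $d$.

Take a Schwartz function $V\geq0$ with $V\geq1$ on the unit disc and $\widehat V$ compactly supported. By Cauchy--Schwarz in $n$ and $q$, it suffices to show that
\begin{equation}\label{eq:CS}
\avg_q\sum_nV(n/\sqrt N)\Big|\avg_\alpha\epsilon_{\alpha,q}\Phi_{\alpha,q}(n)\Big|^2\lle Q^{-5/156},
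\end{equation}
where $N_1\leq N\lle N_1$ is large enough to cover the support of $a_n$.

\smallskip
\noindent\textbf{Step 1: the four small terms.} Here $\Phi_{\alpha,q}(n)=p^{-1}\sum_db_d^\alpha K_\alpha(n,d)K_q(n,d)$. This function has period $\alpha q$ and mean zero modulo $\alpha$. Since $N$ is much larger than $A^2Q^2$, Poisson summation shows that distinct $\alpha$ are orthogonal. So \eqref{eq:CS} is
\[
\lle\frac1{Ap^2}\cdot\frac{N_1}{AQ^2}\cdot\frac{N_2}{AQ^2}\ll\frac{T^2}A,
\]
which is acceptable.

\smallskip
\noindent\textbf{Step 2: Poisson summation.} From now on,
\[
\Phi_{\alpha,q}(n)=\frac1{\sqrt p}\sum_db_d^\alpha\,e\Big[\frac{\kappa_\pi\overline\alpha n(\alpha qd)^{-1}}\pi\Big]K_\alpha(n,d)K_q(n,d).
\]
The kernel has norm at most $1$ modulo $c$, and $N_2\leq N(c)\leq N_1$. The diagonal terms $\alpha=\alpha'$ in \eqref{eq:CS} thus contribute $\lle N_1/(AN(c))\ll Q^{-1/26}$.

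For $\alpha\neq\alpha'$, apply Poisson summation modulo $M=\pi\alpha\alpha'q$. The sum over $n$ becomes
\[
\frac N{N(M)}\sum_{h\in\OO}\widehat V\Big(\frac{h\sqrt N}M\Big)\sum_{d,d'}b_d^\alpha\,\overline{b_{d'}^{\alpha'}}\,u_q(d)u'_q(d')U_q(d,d'),
\]
where the sum modulo $\pi$ restricts $d,d'$ to
\begin{equation}\label{eq:hyperbola}
\kappa_\pi\big(\overline\alpha\alpha'd^{-1}-\overline{\alpha'}\alpha d'^{-1}\big)+h\equiv0\pmod\pi.
\end{equation}
This congruence does not involve $q$.

The function $u_q(d)$ is the Fourier transform of $K_\alpha(\cdot,d)$ at a unit multiple of $h$. It has period $\alpha$ and vanishes if $h=0$. By \eqref{eq:kernel} and the size of Gauss sums, it is $O(1)$. The same holds for $u'_q$ and $\alpha'$. The matrix $U_q$ on $\OO/q$ is a product of two local kernels and a unitary diagonal matrix. So it has norm at most $1$, and $\sum_{d\bmod q}U_q(d,d')=0$.

There are $\ll N(M)/N$ non-zero values of $h$, and none is divisible by $\pi$. It therefore suffices to fix $\alpha,\alpha',h$ and to show that
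\begin{equation}\label{eq:Sigma}
\Sigma:=\avg_q\epsilon_q\sum_{d,d'\text{ satisfying }\eqref{eq:hyperbola}}b_d^\alpha\,\overline{b_{d'}^{\alpha'}}\,u_q(d)u'_q(d')U_q(d,d')\lle Q^{-5/156}
\end{equation}
for arbitrary $|\epsilon_q|\leq1$.

\smallskip
\noindent\textbf{Step 3: decomposition into blocks.} Represent the classes modulo $\pi$ by the Gaussian integers $x$ in the square $\pi\cdot([0,1)+i[0,1))$. By \eqref{eq:hyperbola}, the class $x'$ of $d'$ is determined by the class $x$ of $d$, through a fractional linear map that is not affine. Write $d=x+\pi t$ and $d'=x'+\pi t'$. We let $t,t'$ range over a fixed square box containing $J$ points, where $AQT\leq J\lle AQT$. Define matrices
\[
Y_{x,q}(t,t'):=\epsilon_qu_q(d)u'_q(d')U_q(d,d'),\qquad Y_x:=\avg_qY_{x,q}.
\]
Each class modulo $q$ meets the box $O(J/Q^2)$ times, so $\|Y_{x,q}\|\ll J/Q^2$ in operator norm.

Let $\mathbf b_x$ be the vector $(b^\alpha_{x+\pi t})_t$, and define $\mathbf b'_{x'}$ likewise. By H\"older's inequality and \eqref{eq:bnorm},
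\[
\sum_x\|\mathbf b_x\|_2^{12/5}\leq J^{1/5}\sum_d|b_d^\alpha|^{12/5}\lle p^{-1/5}.
\]
A second application of H\"older's inequality gives
\begin{equation}\label{eq:holder}
|\Sigma|\leq\sum_x\|Y_x\|\,\|\mathbf b_x\|_2\|\mathbf b'_{x'}\|_2\lle\Big(\frac1p\sum_x\operatorname{tr}(Y_xY_x^*)^3\Big)^{1/6}.
\end{equation}

\smallskip
\noindent\textbf{Step 4: the sixth moment.} Expand the trace as an average over $q_1,\dots,q_6$. There are $O(Q^3)$ tuples in which every prime occurs at least twice, and each has trace $\ll J(J/Q^2)^6$. They contribute $\lle(J/Q^3)(J/Q^2)^6$ to the mean over $x$.

Suppose instead that some $q_i$ occurs only once. Let $m$ be the product of $N(\alpha\alpha')$ and the distinct primes among the $q_i$. The trace is a sum of $J^6$ bounded functions of $(x,x')\bmod m$. Each has mean zero, as one sees by averaging $x$ modulo $q_i$. We claim that every pair of classes modulo $m$ contains
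\begin{equation}\label{eq:equi}
p/m^4+O(\sqrt p\log^4p)
\end{equation}
of the pairs $(x,x')$.

Indeed, the real and imaginary parts of $\overline\pi x$ are the least non-negative residues modulo $p$ of two linear functions of $x\bmod\pi$. Prescribing $x\bmod m$ means prescribing both of them modulo $m$. As a function on $\OO/\pi$, this condition therefore has Fourier coefficients with $\ell^1$-norm $O(\log^2p)$. Its mean is $m^{-2}+O(p^{-1/2})$, by counting lattice points in a square. The same applies to $x'$. Since $x\mapsto x'$ is not affine, Weil's bound for Kloosterman sums gives $\sum_xe[(yx+y'x')/\pi]\ll\sqrt p$ unless $y\equiv y'\equiv0$. This proves \eqref{eq:equi}.

These tuples thus contribute $\lle J^6m^4p^{-1/2}\lle Q^{46}P^{-1/2}\leq X^{-1/10}$ to the mean over $x$. Inserting both contributions into \eqref{eq:holder} gives
\[
\Sigma\lle\frac{AT}Q\Big(\frac{AT}{Q^2}\Big)^{1/6}=Q^{-5/156},
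\]
which is \eqref{eq:Sigma}.
\end{proof}

\section{The correlation of Gauss sums with the Jacobi symbol}\label{sec:corr}

\begin{prop}[Correlation estimate]\label{prop:corr}
Let $z_0,\xi,\omega,W$ be as in Section \ref{sec:farey}, and let $\delta_0=1/104000$. Then
\[
\sum_{n\text{ primary}}g^\sharp(n)\xi(n)\omega(n)\,\sigma(z_0n)\,e\big(2^{-j}\Im(z_0n)\big)W\Big(\frac{z_0n}{\sqrt X}\Big)\lle X^{1-\delta_0}.
\]
\end{prop}

\begin{proof}
Choose $W_0=1$ on the support of $W$. The sum is then $\int_{\C/\OO}\widehat\cA\widehat\cB$. This is $\lle X$ by \eqref{eq:norms}, so we may assume that $E<Q$.

\smallskip
\noindent\textbf{Step 1: the circle method.} Let $\phi\geq0$ be smooth, supported in the unit disc, and of integral $1$. Following Jutila \cite{Jut}, put
\[
\Delta(\theta):=\frac XF\sum_c\sum_{\substack{f\in\OO\\(f,c)=1}}\phi\big(\sqrt X(\theta-f/c)\big).
\]
This function has mean $1$ on $\C/\OO$. Its other Fourier coefficients are $F^{-1}\widehat\phi(n/\sqrt X)\sum_cr_c(n)$, where $r_c$ is the Ramanujan sum. For $n\neq0$,
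\[
\sum_c|r_c(n)|\ll_\varepsilon N(n)^\varepsilon PA\big(Q+Q^2\,\#\{q:q\mid n\}\big).
\]
By Parseval's identity,
\begin{equation}\label{eq:jutila}
\|\Delta-1\|_2^2\lle F^{-2}XP^2A^2Q^3\lle T^{-1}.
\end{equation}

An integral against $\Delta$ is an average over the points $f/c+\beta$ with $|\beta|\leq X^{-1/2}$. The factors $e[\pm\beta z]$ can be absorbed into $W$ and $W_0$. So Proposition \ref{prop:second} gives $\int\Delta|\widehat\cA|^2\lle X$. Since $|\Delta-1|\leq\Delta+1$, we obtain from \eqref{eq:norms} and \eqref{eq:jutila} that
\[
\int|\Delta-1||\widehat\cA\widehat\cB|\leq\Big(\int(\Delta+1)|\widehat\cA|^2\Big)^{1/2}\|\Delta-1\|_2^{1/2}\|\widehat\cB\|_4\lle XT^{-1/4}=X^{1-\delta_0}.
\]
It remains to bound the average over $\beta$ of $F^{-1}\sum_c\sum_f^*\widehat\cA(f/c)\widehat\cB(f/c)$.

\smallskip
\noindent\textbf{Step 2: generic characters and good residues.} We have $\int\Delta|\widehat\cB|^2\leq\|\Delta\|_2\|\widehat\cB\|_4^2\lle X$. By Proposition \ref{prop:second}, replacing $\widehat\cA$ by $\widehat\cA_{\rm gen}$ therefore costs $\lle XQ^{-1/26}$.

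Let $\Delta'$ be the part of $\Delta$ coming from residues that are not good. Then
\[
\|\Delta'\|_2^2\leq\int\Delta'\Delta\leq Q^{-1}+\|\Delta'\|_2\|\Delta-1\|_2,
\]
so $\|\Delta'\|_2\lle T^{-1/2}$. Hence $\int\Delta'|\widehat\cB|^2\lle XT^{-1/2}$, and removing these residues costs $\lle XT^{-1/4}$.

\smallskip
\noindent\textbf{Step 3: the main sum.} Generic characters are primitive, so
\[
\widehat\cA_{\rm gen}(f/c)=\frac1{\varphi(c)}\sum_{\chi\text{ generic}}\tau(\overline\chi)\chi(-f)\sum_z\cA(z)\chi(z).
\]
By Proposition \ref{prop:dualB} and \eqref{eq:dualA}, up to a negligible error,
\[
\frac1F\sum_c\sum_{f\text{ good}}\widehat\cA_{\rm gen}(f/c)\widehat\cB(f/c)=X\int\sum_c\frac{N(c)}F\,\epsilon_c\sum_{n,d}a_nb_dK_c(n,d).
\]
Write $b_d(q)=b_d(Q)+\int_Q^{2Q}\mathbf 1_{t<q}\,b'_d(t)\,dt$. This reduces us to coefficients that are independent of $q$ and satisfy \eqref{eq:bnorm}. For each $\pi$, Proposition \ref{prop:bilinear} now applies, and the whole expression is $\lle XQ^{-5/312}\leq X^{1-\delta_0}$.
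\end{proof}

\section{Proof of Theorem \ref{thm:sign}}\label{sec:proof}

\subsection{The formula of Matthews}

Let $p,a,b$ be as in \eqref{eq:ab}. The theorem of Matthews \cite{Mat} (see also \cite[\S4.2]{BEW}) states that
\begin{equation}\label{eq:matthews}
\sum_{x\bmod p}e\Big(\frac{x^4}p\Big)-\sqrt p=\pm\sgn(b)\leg{|b|}{|a|}\Big(2\leg2pp-2a\sqrt p\Big)^{1/2}.
\end{equation}
The square root is positive or positive imaginary, and the explicit sign $\pm$ depends only on $|b|\bmod8$.

Let $\varpi=\pm(a+i|b|)$ be primary, and put $G=\sum_{x\bmod p}\eta_\varpi(x)e(x/p)$. The left side of \eqref{eq:matthews} is $G+\eta_\varpi(-1)\overline G$, and $G^2=-\eta_\varpi(-1)\varpi\sqrt p$ \cite{BEW}. Together these determine $G$. Also $G=\eta_\varpi(2\Re\varpi)\sqrt p\,g(\varpi)$, where the symbol depends only on $\varpi\bmod16$ by quartic reciprocity. Therefore
\[
\sgn(b)=g(\varpi)\sigma(\varpi)\Theta(\varpi),
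\]
where, on each quadrant and each class modulo $16$, the function $\Theta(z)$ is a unimodular constant times a branch of $(z/|z|)^{-1/2}$.

We may assume that $k\geq5$, and we take $j=k+1$. We will show that for some absolute $\delta_1>0$,
\begin{equation}\label{eq:smooth}
\sum_{z\text{ primary}}\Lambda(z)g(z)\sigma(z)\Psi(z)W(z/\sqrt X)\lle X^{1-\delta_1}.
\end{equation}
Here $\Psi$ is the indicator of a class modulo $2^k$. The weight $W$ is supported in an open quadrant, and either $W(z)$ or $W(-z)$ is admissible.

This implies the theorem. Indeed, split the sum in Theorem \ref{thm:sign} into dyadic ranges and quadrants, and smooth the boundary of each region at scale $\sqrt X/E$. The smoothing costs $O(X/E+\sqrt X)$. The factors $\Theta(z)$ and $1/\log N(z)$ go into $W$, and $g$ vanishes on higher prime powers. Then take $E$ to be a sufficiently small power of $X$.

We apply Vaughan's identity to \eqref{eq:smooth} with a parameter $U$, which will be a small power of $X$.

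\subsection{Type II sums}

These are bilinear forms in primary $w,z$ with $N(w),N(z)>U$ and divisor-bounded coefficients. The function $g\sigma$ vanishes unless its argument has squarefree norm. For such $w,z$, Friedlander and Iwaniec \cite[Lemma 20.1]{FI} show that
\[
\sigma(wz)=\pm\,\eta_w(\overline z)^2\sigma(w)\sigma(z),
\]
where the sign depends only on $w,z$ modulo $8$ and on the quadrants containing $w$, $z$, and $wz$. Combining this with \eqref{eq:twisted} gives
\[
(g\sigma)(wz)=\pm\leg{N(z)}{N(w)}(g\sigma)(w)\,(g\sigma)(z).
\]
Fix the residue classes and quadrants, and separate the variables in $W$ by Fourier and Mellin inversion. Heath-Brown's quadratic large sieve \cite{HB} says that the matrix $(\frac nm)$, over odd squarefree $m\leq M$ and $n\leq N$, has norm $\ll_\varepsilon(MN)^\varepsilon(M+N)^{1/2}$. The Type II sums are therefore $\lle XU^{-1/2}$.

\subsection{Type I sums}

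Here we must bound
\[
\sum_{m\mid z}g(z)\sigma(z)\Psi(z)W(z/\sqrt X)
\]
for each squarefree primary $m$ with $N(m)\leq U^2$, after absorbing a logarithm into $W$. Write $z=mz'$ and apply \eqref{eq:twisted}. Then use
\[
g(z')=\sum_{z'=u^4n}\mu(u)N(u)g^\sharp(n).
\]

We first discard the terms with $N(u)>U^3$. We have $\sigma(z)^2\leq\sum_{f^2\mid z}f^2$, where $f$ runs over positive integers. Hence, for squarefree $u$,
\[
\sum_{\substack{0<N(z)\leq E^2X\\u^4\mid z}}\sigma(z)^2\ll E^2X\sum_f\frac{f^2}{N(\operatorname{lcm}(f^2,u^4))}\lle\frac X{N(u)^2}.
\]
By Cauchy--Schwarz, the discarded terms contribute
\[
\lle\sum_{N(u)>U^3}N(u)\Big(\frac X{N(u)^4}\Big)^{1/2}\Big(\frac X{N(u)^2}\Big)^{1/2}\ll XU^{-3}.
\]

For each remaining $u$, put $z_0=\pm mu^4$ and $\xi=\eta_m^2$, with the sign chosen so that the weight is admissible as a function of $z_0n$. Since $\sigma(-z)$ and $\sigma(z)$ differ by a sign depending on $z\bmod4$ in each quadrant, the sum over $n$ has the form in Proposition \ref{prop:corr}, except that $\omega(n)$ is replaced by
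\[
\Psi_1(n)\,e\big(-2^{-j}\Im(z_0n)\big)
\]
for a bounded function $\Psi_1$ of period $2^{j-1}$. This expression changes sign when $n$ is multiplied by $1+2^{j-1}i$, which is a fourth power in $U_\lambda$. It is therefore a bounded combination of characters $\omega$ modulo $2^j$ with $\omega^4\neq1$. Proposition \ref{prop:corr}, with $E$ replaced by $EU^{14}$, bounds the sum over $n$ by $\lle U^{O(1)}X^{1-\delta_0}$.

Summing over $m$ and $u$, and adding the Type II sums, we find that the left side of \eqref{eq:smooth} is
\[
\lle XU^{-1/2}+U^{O(1)}X^{1-\delta_0}.
\]
Taking $U$ to be a sufficiently small power of $X$ proves \eqref{eq:smooth}, and hence Theorem \ref{thm:sign}. \qed

\end{document}
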